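\documentclass{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{fact}[thm]{Fact}
\newtheorem*{thmA}{Theorem A}
\newtheorem*{thmB}{Theorem B}
\newtheorem*{thmC}{Theorem C}
\newtheorem*{thmD}{Theorem D}
\newtheorem*{thmE}{Theorem E}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}

\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\one}{\mathbf{1}}

\begin{document}

\title{Addition and the primes define multiplication}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We give a sieve-theoretic condition under which a set of natural numbers,
together with addition, defines multiplication. It applies to the set of
primes, for which the conclusion had been derived from Dickson's conjecture,
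and to every set of primes of positive upper relative density. As a
consequence, the expansion of $(\R,<,+)$ by the primes and an irrational
multiple of $\N$ defines every projective set.
\end{abstract}

\maketitle

\section{Introduction}

Hieronymi and Tychonievich \cite{HT} found a criterion that recovers
multiplication from order, addition and seemingly weak additional predicates.
We prove such a criterion for predicates that come from a sieve.

\begin{thmA}
Let $Q$ be a set of primes with $\sum_{q\in Q}1/q=\infty$, let $\theta>0$, and
let $A\subseteq\N$ be such that
\begin{itemize}
\item[(i)] whenever $q\in Q$ divides $a\in A$ and $q\le a^{\theta}$, also $q^2$
divides $a$,
\item[(ii)]
$\displaystyle\limsup_{X\to\infty}\ \frac{|A\cap[1,X]|}{X}
\prod_{q\in Q,\ q\le X}\Big(1-\frac1q\Big)^{-1}>0$.
\end{itemize}
Then $(\Z,<,+,A)$ defines multiplication. Moreover, the set of
$\exists^*\forall^*\exists^*$-sentences true in $(\Z,<,+,0,1,A)$ is undecidable.
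\end{thmA}

Condition (i) forces the upper limit in (ii) to be finite. So (ii) asks that,
infinitely often, $A$ has the largest order of magnitude that (i) permits. The
most important example is the set $P$ of primes.

\begin{thmB}
The structure $(\N,+,P)$ defines multiplication. In particular, its theory is
undecidable.
\end{thmB}

Bateman, Jockusch and Woods \cite{BJW} obtained this conclusion in 1993 assuming
Dickson's conjecture, the linear case of Schinzel's Hypothesis H. Under the same
assumption, Boffa \cite{Boffa} extended it to the primes in a reduced residue
class. We know of no earlier unconditional proof even of the undecidability.
C\'egielski, Richard and Vsemirnov \cite{CRV} record it as an open problem,
together with the undecidability of $(\N,+,n\mapsto p_n)$, where $p_n$ is the
$n$-th prime. Theorem B settles both problems. For the squarefree integers, whose
finite patterns can be determined, the analogue of Theorem B is due to Bhardwaj
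and Tran \cite{BT}. See B\`es \cite{Bes} for a survey of the area.

The hypotheses of Theorem A pass to large subsets, so we get considerably more
than Theorem B.

\begin{thmC}
Let $\Sigma$ be the set of primes, or the set of positive integers that are sums
of two squares. If $A\subseteq\Sigma$ and
\[
\limsup_{X\to\infty}\frac{|A\cap[1,X]|}{|\Sigma\cap[1,X]|}>0,
\]
then $A$ satisfies the hypotheses of Theorem A for suitable $Q$ and $\theta$.
Hence $(\N,+,A)$ defines multiplication.
\end{thmC}

The gaps of such a set $A$ may tend to infinity. Theorem C is therefore out of
reach of arguments that find prescribed constellations in $A$, even if Dickson's
conjecture is granted. For sets of primes the density assumption is sharp:
Theorem E in Section 4 shows that it cannot be relaxed by any factor tending to
zero.

On the real line, $(\R,<,+,\alpha\N,\beta\N,\gamma\N)$ defines multiplication
when $\alpha,\beta,\gamma$ are linearly independent over $\Q$
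\cite[Theorem C]{HT}. The case of two progressions was left open there, and it
turned out to be tame. Extending work of Hieronymi \cite{H}, Hieronymi, Ma, Oei,
Schaeffer, Schulz and Shallit \cite{Sturm} showed that the common theory of the
structures $(\R,<,+,\Z,\alpha\Z)$, for irrational $\alpha\in(0,1)$, is decidable.
Thus none of them defines multiplication. This changes when one of the two
progressions is replaced by the primes.

\begin{thmD}
Let $A$ be as in Theorem A, for instance $A=P$, and let $\alpha>0$. Then
$(\R,<,+,A,\alpha\N)$ defines multiplication on $\R$ if and only if $\alpha$ is
irrational. The same holds for $(\R,<,+,A,\alpha A)$.
\end{thmD}

These structures also define $\N$. For irrational $\alpha$ they therefore define
every projective set.

Let us explain the proof of Theorem A and where its ingredients come from. The
arguments in \cite{HT} and \cite{BJW} choose parameters that reproduce a given
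configuration exactly. For translates of $P$ this calls for the prime tuples
conjecture. We avoid it in two steps. First, it suffices to have a definable
family that captures a fixed positive proportion of any finite set $S$, and no
point outside $S$. The missing values of the squaring function can then be
restored from second differences. This is an instance of self-correction in the
sense of Blum, Luby and Rubinfeld \cite{BLR}.

Second, we replace the question whether $d+s$ is prime by the question whether
$d+s=p'-p$ for primes $p,p'$ with $p$ in a given short interval. For even $d+s$,
the expected number of such representations is roughly proportional to
$\prod_{q\mid d+s}(1+1/q)$. This factor is unbounded, and congruence conditions
on $d$ make it large just for $s\in S$. If the length of the interval is chosen
correctly, each $s\in S$ is represented with probability bounded below, while
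the other $s$ are very unlikely to be represented. The use of congruences to
prescribe an arithmetic function at consecutive integers is classical; see
Erd\H{o}s and Schinzel \cite{ES}. The lower bound for the probability follows
Schnirelmann's method \cite{Sch} of combining the Cauchy--Schwarz inequality
with Brun's sieve. Besides that sieve, Theorem B needs only the estimates of
Chebyshev and Mertens.

Section 2 introduces the definable families we need and collects the sieve
estimates. Theorems A to D are proved in Section 3, and Section 4 examines their
hypotheses.

\subsection*{Notation}
Throughout, $\N$ is the set of positive integers, $[n]=\{k\in\N:k\le n\}$, and
$q$ denotes a prime. Definable means definable with parameters. Over $\Z$ and
$\N$ parameters can be eliminated, since each element is definable. Writing
integers as differences shows that $(\N,+,A)$ and $(\Z,<,+,A)$ define the same
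subsets of each $\N^k$. The standard estimates for primes that we use can be
found in \cite{MV}.

\section{Definitions}

\begin{defn}
Let $\mathcal Z$ be an expansion of $(\Z,<,+,0,1)$ and let $0<c<1$. A definable
family $(T_y)_{y\in\Z^k}$ of subsets of $\Z$ is a \textbf{$c$-sampler} if for
every finite $S\subseteq\N$ there is $y\in\Z^k$ such that
\[
T_y\subseteq S\quad\text{and}\quad |T_y|\ge c|S|.
\]
\end{defn}

\begin{lem}\label{lem:sampler}
If $\mathcal Z$ defines a $c$-sampler for some $c$, then $\mathcal Z$ defines
multiplication. If the sampler is defined by an existential formula, then the
graph of squaring is defined by an $\exists^*\forall^*\exists^*$-formula.
\end{lem}

\begin{proof}
Apply the sampler to $S$, then to the part of $S$ not yet covered, and so on.
This shows that the unions of $l$ members of the family form a
$(1-(1-c)^l)$-sampler. So we may assume that $c\ge 29/30$.

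For $y\in\Z^k$ and $M\in\Z$, put
\[
G_{y,M}=\{(a,b)\in\N^2: a+b\le M\text{ and }
\{t,\,t+a,\,t+a+b\}\subseteq T_y\text{ for some }t\}.
\]
Let $R_{y,M}(x,z)$ say that there are $a,b_0,b_1,b_2$ with
\[
(a,b_0),\ (a+x,b_1),\ (a+2x,b_2)\in G_{y,M}
\quad\text{and}\quad b_0-2b_1+b_2=2z.
\]
Let $n\in\N$ and $m\in\Z$. We claim that $m=n^2$ if and only if there are $y,M$
such that
\begin{itemize}
\item[(a)] $R_{y,M}(n,m)$,
\item[(b)] for all $z$, if $R_{y,M}(0,z)$, then $z=0$,
\item[(c)] for all $x\in[n]$ and all $z$, if $R_{y,M}(x,z)$, then
$R_{y,M}(x-1,z-2x+1)$.
\end{itemize}
If (b) and (c) hold, induction on $x$ shows that $R_{y,M}(x,z)$ implies $z=x^2$
for $0\le x\le n$. Then (a) gives $m=n^2$.

For the converse, let $M=3n+9n^2$ and
\[
S=\bigcup_{a\in[3n]}\{3Ma,\ 3Ma+a,\ 3Ma+a+a^2\}.
\]
Each of these $3n$ triples has diameter at most $M$, and distinct triples are at
distance at least $2M$. Choose $y$ such that $T_y\subseteq S$ and
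$|S\setminus T_y|\le |S|/30=3n/10$. Then
\[
G_{y,M}=\{(a,a^2):a\in[3n]\setminus O\}
\]
for some set $O$ with $|O|\le 3n/10$. Since $a^2-2(a+x)^2+(a+2x)^2=2x^2$, the
relation $R_{y,M}(x,z)$ implies $z=x^2$. If $0\le x\le n$, then at most
$3|O|<n$ values $a\in[n]$ have one of $a,a+x,a+2x$ in $O$. Any other $a\in[n]$
witnesses $R_{y,M}(x,x^2)$. So (a), (b) and (c) hold with $m=n^2$, and the claim
follows.

Thus squaring is definable on $\N$, hence on $\Z$, and the identity
$2xz=(x+z)^2-x^2-z^2$ defines multiplication. If the sampler is existentially
defined, so is $R$, and the definition of squaring has the stated form.
\end{proof}

From here to the end of the proof of Theorem A, fix $A$, $Q$ and $\theta$ as in
that theorem. We may assume that $2\notin Q$ and $\theta\le1$.

Let $\Omega_q$ be the set of integers divisible by $q$ but not by $q^2$. It is a
union of residue classes modulo $q^2$ and has density $\rho(q)=q^{-1}-q^{-2}$.
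If $q\nmid k$, then $\Omega_q$ and $\Omega_q-k$ are disjoint. From
$(1-\rho(q))(1+1/q)=1+q^{-3}$ we get
\begin{equation}\label{eq:rho}
\frac1{1-\rho(q)}\le 1+\frac1q
\qquad\text{and}\qquad
1-\frac1{q^2}\le\frac{1-2\rho(q)}{(1-\rho(q))^2}\le1.
\end{equation}
For $X\in\N$ put
\[
B=B(X)=A\cap(\sqrt X,X],\qquad
V=V(X)=\prod_{q\in Q,\ q\le X}(1-\rho(q)).
\]
By (i), the set $B$ is disjoint from $\Omega_q$ for all $q\in Q$ with
$q\le X^{\theta/2}$. The divergence of $\sum_{q\in Q}1/q$ and Mertens' theorem
give
\begin{equation}\label{eq:V}
V\to0\quad\text{and}\quad 1/V=O(\log X)\qquad\text{as }X\to\infty.
\end{equation}
Moreover, $V$ differs from $\prod_{q\in Q,\,q\le X}(1-1/q)$ by a bounded factor,
and $\sqrt X=o(XV)$. By (ii) we can therefore fix $\delta\in(0,1]$ such that
$|B|\ge\delta XV$ for infinitely many $X$. We call these $X$ \textbf{good}.

\begin{defn}
Let $F\subseteq Q$ be finite and put $W_F=\prod_{q\in F}q^2$. Let
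$U_F\subseteq\Z/W_F\Z$ be the set of classes that avoid $\Omega_q$ for all
$q\in F$. For $k\in\N$ put
\[
\gamma_F=\frac{|U_F|}{W_F}=\prod_{q\in F}(1-\rho(q)),\qquad
\sigma_F(k)=\prod_{q\mid k,\ q\notin F}\Big(1+\frac1q\Big).
\]
For a class $r\in\Z/W_F\Z$ put
\[
N_F(r)=|B\cap r|,\qquad N_F(r,k)=|B\cap(B-k)\cap r|,\qquad
\nu_F(r)=\frac{|U_F|}{XV}\,N_F(r).
\]
\end{defn}

We use Brun's upper bound sieve in the following form.

\begin{fact}\label{fact:sieve}
There is an absolute constant $C_0\ge1$ with the following property. Let $I$ be
a set of $H$ consecutive integers, and let $Q'$ be a set of odd primes not
exceeding $H$. For $q\in Q'$, let $E_q$ be a union of residue classes modulo
$q^2$, of density $e(q)\le2/q$. Then
\[
\Big|I\setminus\bigcup_{q\in Q'}E_q\Big|\le C_0H\prod_{q\in Q'}(1-e(q)).
\]
\end{fact}

This is the upper bound in the fundamental lemma of the sieve
\cite[Fundamental Lemma 6.3]{IK}, in dimension $2$. Indeed, if $d$ is a product
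of distinct primes from $Q'$, then
$|I\cap\bigcap_{q\mid d}E_q|=H\prod_{q\mid d}e(q)+O(d^2)$. Use sieve weights of
level $H^{1/4}$ for the primes of $Q'$ below a small fixed power of $H$. The
remainders add up to $O(H^{3/4})$, while the main term is $\gg H/(\log H)^2$. By
Mertens' theorem, the remaining primes of $Q'$ change the product by a bounded
factor.

\begin{lem}\label{lem:upper}
There is $C\ge1$, depending only on $\theta$, with the following property. Let
$F\subseteq Q$ be finite and let $X$ be sufficiently large in terms of $F$. Then
for all $r\in\Z/W_F\Z$ and $k\in\N$,
\[
\nu_F(r)\le C\,\one_{U_F}(r)
\qquad\text{and}\qquad
N_F(r,k)\le C\sigma_F(k)\frac{XV^2}{\gamma_F^2W_F}\,
\one_{U_F}(r)\one_{U_F}(r+k).
\]
\end{lem}

\begin{proof}
We omit the subscript $F$. For large $X$, every $q\in F$ is at most
$X^{\theta/2}$. So $B$ meets only classes in $U$, which accounts for the
indicator functions.

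Represent $r$ by an element of $[W]$. The members of this class in $[X]$ have the
form $r+Wt$ with $0\le t<H:=\lceil X/W\rceil$. For large $X$ we have
$X^{\theta/2}\le H\le2X/W$. Let $Q'=\{q\in Q\setminus F:q\le X^{\theta/2}\}$. By
Mertens' theorem there is $C_1\ge1$, depending only on $\theta$, such that
\[
\prod_{q\in Q'}(1-\rho(q))\le C_1V/\gamma .
\]
Since $W$ is invertible modulo $q^2$ for $q\in Q'$, the set
$E_q=\{t:r+Wt\in\Omega_q\}$ has density $\rho(q)$. Fact \ref{fact:sieve} gives
$N(r)\le2C_0C_1XV/(\gamma W)$, that is, $\nu(r)\le2C_0C_1$.

For the second bound, keep $E_q$ if $q\mid k$. If $q\nmid k$, replace it by
$\{t:r+Wt\in\Omega_q\cup(\Omega_q-k)\}$, which has density $2\rho(q)$. By
\eqref{eq:rho}, the product in Fact \ref{fact:sieve} is now at most
$\sigma(k)\prod_{q\in Q'}(1-\rho(q))^2$. So $C=2C_0C_1^2$ works for both bounds.
\end{proof}

\begin{lem}\label{lem:sigma}
Let $F\subseteq Q$ be finite and let $L$ be sufficiently large in terms of $F$.
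Then for every class $r\in\Z/W_F\Z$,
\[
\sum_{k\in[L]\cap r}\sigma_F(k)^2\le\frac{5L}{W_F}.
\]
\end{lem}

\begin{proof}
Let $d$ range over squarefree numbers coprime to $W_F$, and put
$w(d)=\prod_{q\mid d}(3/q)$. Since $(1+1/q)^2\le1+3/q$, we have
$\sigma_F(k)^2\le\sum_{d\mid k}w(d)$. So the sum in the lemma is at most
\[
\sum_{d\le L}w(d)\Big(\frac{L}{dW_F}+1\Big)
\le\frac{L}{W_F}\prod_q\Big(1+\frac3{q^2}\Big)
+\prod_{q\le L}\Big(1+\frac3q\Big).
\]
The first product is at most $\zeta(2)^3<9/2$, and the second is
$O((\log L)^3)$.
\end{proof}

We have assumed nothing about the distribution of $A$ in residue classes. As in
the large sieve, orthogonality shows that $A$ cannot be badly distributed to many
coprime moduli at once.

\begin{lem}\label{lem:equi}
Let $F_1,\dots,F_J$ be pairwise disjoint finite subsets of $Q$. For every
sufficiently large good $X$ there is $j\in[J]$ such that
\[
|\{r\in U_{F_j}:\nu_{F_j}(r)<\delta/2\}|\le\frac{4C^2}{\delta^2J}\,|U_{F_j}|.
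\]
\end{lem}

\begin{proof}
Let $F=F_1\cup\dots\cup F_J$. The Chinese remainder theorem identifies $U_F$
with $U_{F_1}\times\dots\times U_{F_J}$. Give this set the uniform probability
measure. By Lemma \ref{lem:upper}, $\nu_F$ is supported on $U_F$ and
$0\le\nu_F\le C$. Its mean on $U_F$ is $\mu:=|B|/(XV)\ge\delta$, and its
conditional expectation given the $j$-th coordinate is $\nu_{F_j}$.

Hence $\nu_{F_j}-\mu$ is the orthogonal projection of $\nu_F$ onto the space of
functions of the $j$-th coordinate with mean zero. These $J$ spaces are pairwise
orthogonal, so
\[
\sum_{j\in[J]}\|\nu_{F_j}-\mu\|_2^2\le\|\nu_F\|_2^2\le C^2.
\]
Take $j$ with $\|\nu_{F_j}-\mu\|_2^2\le C^2/J$ and apply Chebyshev's inequality.
\end{proof}

\section{Proofs}

\subsection*{Proof of Theorem A}
For $y=(n,L,X',X,u,v)\in\Z^6$ let
\[
T_y=\{s\in[n]:\text{for some }h\in[L],\text{ both }u+h\text{ and }v+h+s
\text{ lie in }A\cap(X',X]\}.
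\]
This family is existentially definable in $(\Z,<,+,0,1,A)$.

\begin{prop}\label{prop:main}
The family $(T_y)$ is a $c$-sampler for $c=\delta^4/(2\cdot10^6\,C^2)$.
\end{prop}

\begin{proof}
The empty set belongs to the family. So let $n\in\N$ and let $S\subseteq[n]$ be
nonempty. We will fix $L$, $X'$ and $X$, and then choose $u$ and $v$ at random.

\medskip\noindent\emph{Step 1: the parameters.}
Put $K=2C^2n/c$, so that $K\ge2$, and fix an integer
$J\ge16C^2\delta^{-2}(2K)^n$. Each factor $(1-\rho(q))^{-1}$ is at most $2$, and
the product of these factors over any cofinite subset of $Q$ diverges. So we can
choose pairwise disjoint finite sets $F_{j,s}\subseteq Q\cap(n,\infty)$, for
$j\in[J]$ and $s\in S$, such that
\begin{equation}\label{eq:K}
K\le1/\gamma_{F_{j,s}}\le2K.
\end{equation}
For $s\in[n]\setminus S$ put $F_{j,s}=\emptyset$. Let
$F_j=\bigcup_{s\in[n]}F_{j,s}$.

Now let $X$ be good and sufficiently large in terms of $n$, $K$ and all of
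$F_1,\dots,F_J$. Take $j$ as in Lemma \ref{lem:equi}, put $F=F_j$, and omit the
subscript $F$ from $W$, $U$, $\gamma$, $\sigma$, $N$ and $\nu$. Then
\begin{equation}\label{eq:low}
\gamma\ge(2K)^{-n}\qquad\text{and}\qquad
|\{r\in U:\nu(r)<\delta/2\}|\le\tfrac14(2K)^{-n}|U|.
\end{equation}
Choose multiples $Y$ and $L$ of $W$ such that
\begin{equation}\label{eq:L}
X\le Y\le2X\qquad\text{and}\qquad 1\le KLV^2\le2.
\end{equation}
The modulus $W$ is one of $J$ numbers that were fixed before $X$. So
\eqref{eq:V} shows that for large $X$ this choice is possible, that $L$ is large
enough for Lemma \ref{lem:sigma}, and that $L+n\le\sqrt X$.

\medskip\noindent\emph{Step 2: the local factors.}
By the Chinese remainder theorem there is an integer $b$ with
\[
b\equiv-s\pmod{q^2}\qquad\text{for all }s\in S\text{ and }q\in F_{j,s}.
\]
For $s\in[n]$ put
\[
U(s)=\{r\in U:r+b+s\in U\},\qquad
\kappa_s=\frac{|U(s)|}{\gamma^2W},\qquad \lambda_s=LV^2\kappa_s.
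\]
If $q\in F_{j,s}$, then $q^2\mid b+s$. If $q\in F_{j,t}$ with $t\ne s$, then
$b+s\equiv s-t\not\equiv0\pmod q$, because $q>n$. The condition that defines
$U(s)$ modulo $q^2$ thus has density $1-\rho(q)$ in the first case and
$1-2\rho(q)$ in the second. Hence
\[
\kappa_s=\frac1{\gamma_{F_{j,s}}}
\prod_{q\in F\setminus F_{j,s}}\frac{1-2\rho(q)}{(1-\rho(q))^2}.
\]
By \eqref{eq:rho}, the last product lies between $\prod_q(1-q^{-2})>1/2$ and $1$.
So $K/2\le\kappa_s\le2K$ for $s\in S$ by \eqref{eq:K}, and $\kappa_s\le1$ for
$s\notin S$. With \eqref{eq:L} this gives
\begin{equation}\label{eq:lambda}
\tfrac12\le\lambda_s\le4\quad(s\in S),\qquad\qquad
\lambda_s\le2/K\quad(s\in[n]\setminus S).
\end{equation}

\medskip\noindent\emph{Step 3: the first moment.}
Choose $(u,v)$ uniformly among the $Y^2/W$ pairs in $[Y]^2$ with
$v-u\equiv b\pmod W$. For $s\in[n]$ let
\[
Z_s=|\{h\in[L]:u+h\in B\text{ and }v+h+s\in B\}|.
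\]
For $y=(n,L,\lfloor\sqrt X\rfloor,X,u,v)$ we have $T_y=\{s\in[n]:Z_s>0\}$.

Fix $h\in[L]$. Since $B\subseteq(L+n,Y]$, the map $(u,v)\mapsto(u+h,v+h+s)$ is a
bijection from the pairs for which $h$ is counted in $Z_s$ onto
\[
\{(m,m')\in B^2:m'-m\equiv b+s\pmod W\}.
\]
Using $N(r)=XV\nu(r)/(\gamma W)$ and the fact that $\nu$ vanishes outside $U$, we
obtain
\begin{equation}\label{eq:first}
\begin{split}
\E Z_s&=\frac{WL}{Y^2}\sum_{r\in\Z/W\Z}N(r)N(r+b+s)\\
&=\frac{X^2}{Y^2}\,\lambda_s\cdot
\frac1{|U(s)|}\sum_{r\in U(s)}\nu(r)\nu(r+b+s).
\end{split}
\end{equation}
By Lemma \ref{lem:upper} it follows that
\begin{equation}\label{eq:firstupper}
\E Z_s\le C^2\lambda_s\qquad(s\in[n]).
\end{equation}
Now let $s\in S$. Then $|U(s)|=\kappa_s\gamma|U|\ge(2K)^{-n}|U|$. By
\eqref{eq:low}, at most $|U(s)|/4$ classes $r\in U$ have $\nu(r)<\delta/2$. So
for at least half of the $r\in U(s)$, both $\nu(r)$ and $\nu(r+b+s)$ are at least
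$\delta/2$. The average in \eqref{eq:first} is therefore at least $\delta^2/8$,
and
\begin{equation}\label{eq:firstlower}
\E Z_s\ge\frac14\cdot\frac12\cdot\frac{\delta^2}8=\frac{\delta^2}{64}
\qquad(s\in S).
\end{equation}

\medskip\noindent\emph{Step 4: the second moment.}
The number $Z_s(Z_s-1)$ is twice the number of pairs $h<h+k$ in $[L]$ that are
both counted in $Z_s$. The substitution from Step 3 gives
\[
\E\big(Z_s(Z_s-1)\big)\le\frac{2WL}{Y^2}
\sum_{k\in[L]}\ \sum_{r\in\Z/W\Z}N(r,k)\,N(r+b+s,k).
\]
By Lemma \ref{lem:upper}, a term vanishes unless $r$ and $r':=r+k$ both lie in
$U(s)$. Lemmas \ref{lem:upper} and \ref{lem:sigma}, together with $X\le Y$, now
yield
\begin{align*}
\E\big(Z_s(Z_s-1)\big)
&\le\frac{2C^2LV^4}{\gamma^4W}\sum_{r,r'\in U(s)}\
\sum_{k\in[L]\cap(r'-r)}\sigma(k)^2\\
&\le\frac{2C^2LV^4}{\gamma^4W}\,|U(s)|^2\,\frac{5L}W=10C^2\lambda_s^2.
\end{align*}
For $s\in S$ we conclude from \eqref{eq:lambda} and \eqref{eq:firstupper} that
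$\E(Z_s^2)\le164C^2$. By the Cauchy--Schwarz inequality and
\eqref{eq:firstlower},
\begin{equation}\label{eq:hit}
\Pr(Z_s>0)\ge\frac{(\E Z_s)^2}{\E(Z_s^2)}
\ge\frac{\delta^4}{64^2\cdot164\,C^2}\ge2c\qquad(s\in S).
\end{equation}

\medskip\noindent\emph{Step 5: the choice of $u$ and $v$.}
By \eqref{eq:lambda} and \eqref{eq:firstupper},
\[
\Pr(T_y\not\subseteq S)\le\sum_{s\in[n]\setminus S}\E Z_s\le\frac{2C^2n}K=c.
\]
So by \eqref{eq:hit}, each $s\in S$ satisfies
$\Pr(s\in T_y\text{ and }T_y\subseteq S)\ge c$. Summing over $s\in S$ gives
\[
\E\big(|T_y|\cdot\one_{\{T_y\subseteq S\}}\big)\ge c|S|>0.
\]
Hence some pair $(u,v)$ has $T_y\subseteq S$ and $|T_y|\ge c|S|$.
\end{proof}

By Proposition \ref{prop:main} and Lemma \ref{lem:sampler}, the structure
$(\Z,<,+,A)$ defines multiplication, and squaring has an
$\exists^*\forall^*\exists^*$-definition. With additional unknowns, a Diophantine
equation can be rewritten effectively as a system of linear equations and
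equations of the form $z=x^2$. Its solvability is thus expressed by an
$\exists^*\forall^*\exists^*$-sentence. The last assertion of Theorem A follows
from the unsolvability of Hilbert's tenth problem \cite{Mat}. \qed

\subsection*{Proof of Theorems B and C}
Conditions (i) and (ii) pass to subsets of positive upper relative density. So
it suffices to verify them for $\Sigma$ itself.

For $\Sigma=P$ take $Q=P$ and $\theta=1/2$. Condition (i) is vacuous. Condition
(ii) holds because $|P\cap[X]|\gg X/\log X$ by Chebyshev's theorem, while
$\prod_{q\le X}(1-1/q)\ll1/\log X$ by Mertens' theorem. This proves Theorem B.

For the sums of two squares, let $Q$ be the set of primes $q\equiv3\pmod4$ and
let $\theta=1$. If such a prime divides $x^2+z^2$, it divides both $x$ and $z$,
which gives (i). We have $\sum_{q\in Q,\,q\le X}1/q=\frac12\log\log X+O(1)$, and
$|\Sigma\cap[X]|\gg X/\sqrt{\log X}$ by Landau's theorem \cite{Landau}. So
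$\sum_{q\in Q}1/q$ diverges and (ii) holds. \qed

\subsection*{Proof of Theorem D}
We need the criterion of Hieronymi and Tychonievich in the case where the
discrete set is $\N$.

\begin{fact}[{\cite[Theorem A]{HT}}]\label{fact:HT}
Suppose that an expansion of $(\R,<)$ defines $\N$, a function $f:\N\to\R$ whose
image is dense in an open interval $I$, and a function $g:\R^3\times\N\to\N$.
Suppose that $\{x\in(a,b):g(x,a,b,d)=e\}$ has interior for all $a<b$ in $I$ and
all $e\le d$ in $\N$. Then all subsets of $\N^k$ are definable, for every $k$.
\end{fact}

We first show that $(\R,<,+,A)$ defines $\Z$. Let $\Delta=A-A$. If $s\in T_y$,
then $v-u+s\in\Delta$. Proposition \ref{prop:main} with $S=[n]$ therefore shows
that, for every $n$, the set $\Delta$ contains at least $cn$ out of some $n$
consecutive integers. If $t_1,\dots,t_l\in\Z$ and the sets $\Delta+t_i$ are
pairwise disjoint, it follows that $lcn\le n+\max_{i,j}|t_i-t_j|$ for all $n$.
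Hence $l\le1/c$. Choose such a family with $l$ maximal. Every integer translate
of $\Delta$ then meets some $\Delta+t_i$, so
\[
\Z=\bigcup_{i\in[l]}(t_i+\Delta-\Delta).
\]
Thus $(\R,<,+,A)$ defines $\Z$, and by Theorem A it defines multiplication on
$\Z$. By rescaling, $(\R,<,+,\alpha A)$ defines $\alpha\N$.

Let $\alpha$ be irrational. By the last remark it is enough to treat
$(\R,<,+,A,\alpha\N)$. After replacing $\alpha$ by an integer multiple, we may
assume that $\alpha>1$. Let $I=(0,\alpha)$, and for $m\in\N$ let
\[
f(m)=m-\max\{x\in\alpha\Z:x\le m\}.
\]
The function $f$ is definable and injective. By Kronecker's theorem, it maps each
infinite arithmetic progression in $\N$ onto a dense subset of $I$.

For $a<b$ in $I$ and $e\le d$ in $\N$, let $m_e$ be the least $m\in\N$ with
$m\equiv e\pmod d$ and $f(m)\in(a,b)$. Since multiplication on $\Z$ is definable,
$m_e$ is a definable function of $(a,b,d,e)$. The points $f(m_1),\dots,f(m_d)$
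are distinct. Let $g(x,a,b,d)$ be the least $e\in[d]$ that minimizes
$|x-f(m_e)|$, and let $g$ take the value $1$ on all other arguments. Then
$g(x,a,b,d)=e$ for all $x$ close to $f(m_e)$. By Fact \ref{fact:HT}, every subset
of every $\N^k$ is definable.

The definable map $(i,j,m)\mapsto i-j+f(m)$ from $\N^3$ to $\R$ has dense image.
Each open subset of $\R^3$ is therefore a union of open boxes with endpoints in
this image. Such a union is indexed by a subset of $\N^{18}$, so it is definable.
This applies to the complement of the graph of multiplication.

Finally, let $\alpha$ be rational. Then both structures in Theorem D are reducts
of the expansion of $(\R,<,+)$ by all subsets of all $\N^k$. By Friedman and
Miller \cite{FM}, every subset of $\R$ definable in this expansion has interior
or is nowhere dense. So the expansion does not define $\Q$, and hence does not
define multiplication. \qed

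\section{Remarks on optimality}

\subsection*{1}
Positive upper relative density is the exact threshold in Theorem C for sets of
primes.

\begin{thmE}
Let $\varepsilon:\N\to\R_{>0}$ tend to $0$. Then there is $A\subseteq P$ such
that $|A\cap[X]|\ge\varepsilon(X)\,|P\cap[X]|$ for infinitely many $X$, and
$(\Z,<,+,A)$ does not define multiplication.
\end{thmE}

\begin{proof}
Let $m_1=2$. Given $m_j$, use the prime number theorem for arithmetic
progressions to choose $X_j>m_j$ such that
\[
A_j=\{p\in P:m_j<p\le X_j,\ p\equiv1\pmod{m_j}\}
\]
has at least $\varepsilon(X_j)|P\cap[X_j]|$ elements. Let $m_{j+1}$ be a multiple
of $m_j$ larger than $X_j$. The set $A=\bigcup_jA_j$ has the required size, and
each $a\in A$ with $a\ge m_j$ is congruent to $1$ modulo $m_j$.

The rest is a composition argument in the style of Feferman and Vaught. Let
$m=m_j$. Division by $m$ with remainder identifies $\Z^k$ with
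$\{0,\dots,m-1\}^k\times\Z^k$. Call a product of subsets of these two factors a
rectangle. Equality, the order, the graph of addition and the set $A$ are each a
union of at most two rectangles. A coordinate projection of a rectangle is a
rectangle, and the complement of a union of $l$ rectangles is a union of at most
$2^l$ rectangles. By induction on formulas, every definable set is a union of a
number of rectangles that is bounded independently of $j$.

The graph of multiplication contains the points $(x,m,xm)$ for $0\le x<m$. Such a
point has remainders $(x,0,0)$ and quotients $(0,1,x)$. A rectangle that contains
the points for $x$ and $x'$ also contains $(x,m,x'm)$, which is not in the graph
unless $x=x'$. So the graph is not a union of fewer than $m_j$ rectangles. Since
$m_j\to\infty$, it is not definable.
\end{proof}

This argument says nothing about decidability. We do not know whether
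$(\N,+,A)$ has an undecidable theory for every $A\subseteq P$ with
$\sum_{a\in A}1/a=\infty$.

\subsection*{2}
The divergence of $\sum_{q\in Q}1/q$ cannot be dropped from Theorem A. For
$Q=\emptyset$, the set $A=\N$ satisfies (i) and (ii), and the resulting structure
is Presburger arithmetic.

\subsection*{3}
If Dickson's conjecture is true, then both the order and addition are essential
for Theorem B. Under that conjecture, Kaplan and Shelah \cite{KS} showed that the
theory of $(\Z,+,0,1,P\cup-P)$ is decidable, and Bateman, Jockusch and Woods
\cite{BJW} showed that even the monadic second-order theory of $(\N,<,P)$ is
decidable.

\end{document}
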